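\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}

\title[Exact asymptotics for large Brownian intersections]{Exact tails and limit laws for Brownian motions \\ with large intersections}
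\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a factor $1+o(1)$, the upper tail of the mutual intersection local time of independent Brownian motions in the whole subcritical range, and of the $q$-fold self-intersection local time on the line for every real $q>1$. We also describe the motions conditioned on these tail events. Their occupation measures converge, with no quotient by shifts, to a squared Gagliardo--Nirenberg optimizer with an explicit random center, and the fluctuations are Gaussian. Up to time $T$, the paths of length $t$ are close in total variation to a mixture of ground state diffusions if and only if $T=o(t)$. The main tool is an approximation of the intersection local time by a quadratic polynomial in finitely many additive functionals, accurate on the scale of the overshoot.
\end{abstract}

\maketitle

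\section{Introduction}

\subsection{Large intersections of Brownian motions}

How likely are Brownian paths to intersect far more than usual, and what do they look like when they do? Let $W^1,\dots,W^n$ be independent Brownian motions in $\R^d$ started at the origin. Write $\ell^j_t=\int_0^t\delta_{W^j_s}\dd s$ and $L^j_t=\ell^j_t/t$ for their occupation measures. We treat two models at once.
\begin{itemize}
\item[(S)] \emph{Self-intersections.} Here $n=d=1$, $q>1$ is real, and $I_t=\beta([0,t]^q)=\int_\R\ell_t(x)^q\dd x$.
\item[(M)] \emph{Mutual intersections.} Here $n=q\ge2$ is an integer with $d(q-1)<2q$, and
\[
I_t=\alpha([0,t]^q)=\lim_{\varepsilon\to0}\int_{\R^d}\prod_{j=1}^q(\ell^j_t*p_\varepsilon)(x)\dd x,
\]
where $p_\varepsilon$ is the heat kernel and the limit is in $L^2$ \cite[Chapter~2]{Chen}.
\end{itemize}
The event of interest is $A_t=\{I_t\ge t^q\}$. Set
\begin{equation}\label{eq:theta}
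\tau=\frac{2}{d(q-1)},\qquad \Theta=\inf\Big\{\tfrac12\|\nabla\phi\|_2^2:\phi\in H^1(\R^d),\ \|\phi\|_2=\|\phi\|_{2q}=1\Big\}.
\end{equation}
Let $\psi$ be the unique positive radial minimizer, which is an optimizer of the Gagliardo--Nirenberg inequality. By scaling, $\PP(A_t)=\PP(I_1^\tau\ge t)$. The logarithmic asymptotics
\begin{equation}\label{eq:chen}
\PP(A_t)=e^{-n\Theta t+o(t)}
\end{equation}
can be found in Chen's monograph \cite{Chen}.

Recently Park \cite{Park}, building on the compactification of Mukherjee and Varadhan \cite{MV}, showed that given $A_t$ the occupation measures approach $\psi^2$ up to a common shift. Let $\|\cdot\|_{\mathrm{BL}}$ be the norm dual to the $1$-Lipschitz functions bounded by $1$, and put
\[
\cG_\delta(x)=\Big\{\max_j\|L^j_t(\cdot+x)-\psi^2\|_{\mathrm{BL}}\le\delta\Big\}.
\]
Then \cite[Theorems~1.1 and~1.2]{Park} state that, in both models,
\begin{equation}\label{eq:park}
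\lim_{t\to\infty}\PP\big(\cG_\delta(x)\text{ holds for some }x\in\R^d\,\big|\,A_t\big)=1\qquad\text{for every }\delta>0 .
\end{equation}
These results are on the exponential scale. They do not tell whether the shift stays bounded, and so they do not identify the limit of $L_t$ or of the paths. Our first theorem removes the error term from \eqref{eq:chen}.

\begin{theorem}\label{thm:tail}
In both models there is a constant $\mathsf C\in(0,\infty)$, given by \eqref{eq:constant}, such that
\[
\PP(A_t)\sim\mathsf C\,t^{(d-1)/2}e^{-n\Theta t}\quad(t\to\infty),
\qquad\text{equivalently}\qquad
\PP(I_1\ge a)\sim\mathsf C\,a^{\tau(d-1)/2}e^{-n\Theta a^\tau}\quad(a\to\infty).
\]
In model \textup{(S)}, with $\nu=1/(q-1)$ and $\mathrm B$ the Beta function,
\begin{equation}\label{eq:constant-S}
\mathsf C=\frac{\sqrt{\nu(2\nu+1)}}{\pi}\,\frac{\mathrm B(\nu/2,1/2)^2}{\mathrm B(\nu,1/2)} .
\end{equation}
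\end{theorem}

For instance, $\PP(\int\ell_1(x)^2\dd x\ge a)\sim\frac{\sqrt3\,\pi}{2}e^{-3a^2/2}$. The theorem also decides integrability at the critical constant: $\EE\exp(n\Theta I_1^\tau)=\infty$ in all cases.

Next we remove the shift from \eqref{eq:park} and pass from occupation measures to paths. Let $X$ have density $\psi^n/\|\psi\|_n^n$. Let $\PP^*$ be the law of $n$ paths which, given $X$, are independent solutions of
\[
\mathrm dW_s=\mathrm dB_s+\nabla\log\psi(W_s-X)\dd s,\qquad W_0=0 .
\]
We write $\cF_T$ for the $\sigma$-field generated by the paths up to time $T$.

\begin{theorem}\label{thm:paths}
In both models, conditioned on $A_t$, the tuple $(L^1_t,\dots,L^n_t)$ converges in law, in the weak topology, to $(\psi^2(\cdot-X),\dots,\psi^2(\cdot-X))$. Moreover, for $T=T(t)\le t$,
\[
\lim_{t\to\infty}\ \sup_{F\in\cF_T}\big|\PP(F\mid A_t)-\PP^*(F)\big|=0\qquad\text{if and only if}\qquad T=o(t).
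\]
\end{theorem}

The Gibbs measures of \cite[Theorems~1.3 and~1.4]{Park} are mixtures of conditioned laws, so they inherit a sharp description.

\begin{corollary}\label{cor:gibbs}
Let $0<\gamma<q\tau$ and $\mathrm d\widehat\PP_t=\mathcal Z_t^{-1}\exp\{nt^{1-\gamma}I_t^{\gamma/q}\}\dd\PP$. Put $\vartheta=\gamma/(q\tau)$ and $u_*=(\vartheta/\Theta)^{1/(1-\vartheta)}$. Then
\[
\mathcal Z_t\sim\mathsf C\Big(\frac{2\pi n\Theta}{1-\vartheta}\Big)^{1/2}(u_*t)^{d/2}\exp\{n(u_*^\vartheta-\Theta u_*)t\}.
\]
Under $\widehat\PP_t$, the occupation measures converge in law, and the paths on any fixed time interval converge in total variation, to the limits in Theorem~\ref{thm:paths} with $\psi$ replaced by $u_*^{d/4}\psi(\sqrt{u_*}\,\cdot)$.
\end{corollary}

The closest precedents for Theorem~\ref{thm:paths} concern mean-field Gibbs measures. Bolthausen and Schmock \cite{BS} identified the random center for self-attracting lattice walks. Bolthausen, K\"onig and Mukherjee \cite{BKM} did so for Brownian motion with Coulomb attraction, where its density is also proportional to the optimizer. These papers compare different centers by a path exchange argument. We instead compute the contribution of each center, which gives the prefactor as well.

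Laplace asymptotics up to $1+o(1)$ are known for smooth functionals of ergodic Markov processes \cite{KT,BDT,KL}, and with a manifold of maximizers for independent sums \cite{Bol}. For a hard constraint that is \emph{linear} in $L_t$, with a confining potential, Schmidt \cite{Schmidt} recently proved sharp asymptotics and total variation convergence on fixed time intervals. The threshold $T=o(t)$ parallels a theorem of Diaconis and Freedman on conditioned independent variables \cite{DF}. In our problem the constraint is hard, nonlinear and shift invariant, and the functional is singular. In one dimension, identities in law are available for the local time of the Brownian bridge \cite{CSY}; we do not use them.

\subsection{Fluctuations of the occupation measures}

The Euler--Lagrange equation of \eqref{eq:theta}, with its multipliers fixed by the Pohozaev identities, reads $H\psi=0$, where
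\[
g=\psi^{2q-2},\quad \lambda=q\tau\Theta,\quad E=\lambda-\Theta>0,\quad V=\lambda g,\quad H_0=-\tfrac12\Delta+E,\quad H=H_0-V .
\]
Let $H^{-1}$ be the inverse of $H$ on $\psi^\perp$, extended by $H^{-1}\psi=0$, and let $\sigma^2(f)=2\ip{f\psi}{H^{-1}f\psi}$. Under a law $\mathbf P$, let $\xi^1(u),\dots,\xi^n(u)$, $u\in[0,1]$, be independent cylindrical Brownian motions such that $\ip f{\xi^j(u)}$ has variance $u\sigma^2(f)$. Write $\xi=(\xi^j(1))_{j\le n}$, and let $\cH$ be the Cameron--Martin space of $\xi$.

Fix an orthonormal basis $(v_k)$ of $L^2(\R^d)$ consisting of real functions in $C_c^\infty$, and let $\Pi_N\eta=\sum_{k\le N}\ip{v_k}{\eta}v_k$. For any $n$-tuple $\xi$, with $\eta^j=\psi^{q-2}\xi^j$, define
\[
\Sigma(\xi)=\sum_j\ip g{\xi^j},\qquad \Gamma(\xi)=\sum_j\ip{\nabla g}{\xi^j},\qquad
Q_N(\xi)=\begin{cases}\frac{q-1}2\|\Pi_N\eta^1\|_2^2&\text{in (S)},\\[2pt] \sum_{i<j}\ip{\Pi_N\eta^i}{\Pi_N\eta^j}&\text{in (M)}.\end{cases}
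\]
The following lemma is a consequence of the known nondegeneracy of $\psi$.

\begin{lemma}\label{lem:gauss}
\textup{(i)} There are $\kappa\in(0,1)$, $C$ and $N_0$ such that, for all $N\ge N_0$ and $\zeta\in\cH$,
\[
\lambda Q_N(\zeta)\le\tfrac{1-\kappa}2\|\zeta\|_\cH^2+C\big(\Sigma(\zeta)^2+|\Gamma(\zeta)|^2\big).
\]
\textup{(ii)} The vector $(\Sigma(\xi),\Gamma(\xi))$ has a density $\mathfrak p$. Under $\mathbf P_y=\mathbf P(\,\cdot\mid\Sigma=0,\Gamma=y)$, the variables $Q_N(\xi)$ converge in $L^2$ to a limit $Q$. For every bounded Lipschitz cylinder function $\varphi$, the map $y\mapsto\mathbf E_y[e^{\lambda Q}\varphi]$ is finite and continuous.
\end{lemma}

Let $\hat\xi(\cdot)$ be the centered Gaussian process whose law is proportional to $e^{\lambda Q}\dd\mathbf P_0$. We define the \emph{center} $X_t$ of the paths as a measurably chosen maximizer of $\Phi_t$, and the \emph{overshoot} as $U_t$, where
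\[
\Phi_t(x)=\sum_j\int g(y-x)\,L^j_t(\mathrm dy),\qquad U_t=\frac nq\big(t^{1-q}I_t-t\big).
\]

\begin{theorem}\label{thm:fluct}
In both models, conditioned on $A_t$, the following hold jointly in law, and the limits in different items are independent.
\begin{enumerate}
\item $X_t\to X$.
\item $W^j_t-X_t\to Y^j$, where $Y^1,\dots,Y^n$ are independent with density $\psi/\|\psi\|_1$.
\item $U_t$ converges to an exponential variable with rate $\lambda$.
\item For any finitely many $j$, $u\in[0,1]$ and bounded Lipschitz $f$,
\[
\frac1{\sqrt t}\int_0^{ut}\big(f(W^j_s-X_t)-\ip f{\psi^2}\big)\dd s\to\ip f{\hat\xi^j(u)} .
\]
\end{enumerate}
\end{theorem}

\subsection{Quadratic approximation of intersection local times}

Let $\M^t_x$ be Wiener measure started at $x$ and weighted by $\exp\int_0^t(V(W_s)-E)\dd s$. Let $\MM_x=(\M^t_x)^{\otimes n}$. These measures are not normalized. Put
\[
\xi^j_t(u)=\frac{\ell^j_{ut}-ut\psi^2}{\sqrt t},\qquad \xi_t=\xi_t(1),\qquad
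S=\sqrt t\,\Sigma(\xi_t)=\sum_j\int_0^t(g(W^j_s)-1)\dd s,\qquad R=U_t-S .
\]
Thus $S$ is the linearization of $U_t$ at $\psi^2$. If $\PP_x$ is the law of $n$ Brownian motions started at $x$, then
\begin{equation}\label{eq:tilt}
A_t=\{S+R\ge0\},\qquad \mathrm d\PP_x=e^{-n\Theta t}e^{-\lambda S}\dd\MM_x .
\end{equation}
Under $\MM_x$ the variable $S$ is of order $\sqrt t$, but only its values of order one matter in \eqref{eq:tilt}. We therefore need to control $R$ on events of mass $t^{-1/2}$, with tails that beat the weight $e^{-\lambda S}$. The following estimate does this.

\begin{proposition}\label{prop:approx}
For every $\epsilon>0$ and all sufficiently large $N$, there is $\delta>0$ such that
\[
\MM_x\big[|R-Q_N(\xi_t)|^m;\ S\in J\big]\le t^{-1/2}(\epsilon m)^m
\]
for all $x\in\R^d$, all intervals $J$ of length one, and all even $m$ with $2\le m\le\delta t$.
\end{proposition}

Exponential approximations such as those of \cite{Chen,Park} control $U_t$ up to an error $\epsilon t$. Proposition~\ref{prop:approx} covers all scales from order one up to a small multiple of $t$. The remaining scales are excluded by \eqref{eq:park}, which is the only result we take from \cite{Park}. Our theorems give no rate of convergence, and we do not treat renormalized self-intersections in the plane.

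\subsection{Outline and notation}

The argument has four parts.
\begin{enumerate}
\item Section~\ref{sec:FK} proves a local limit theorem for $S$ under $\MM_x$, together with local tail bounds.
\item Section~\ref{sec:approx} proves Proposition~\ref{prop:approx}.
\item Section~\ref{sec:main} computes the contribution of one center, integrates over centers, and deduces the main results.
\item The appendix proves Lemma~\ref{lem:gauss} and evaluates $\mathsf C$.
\end{enumerate}

Constants $C,c>0$ may change between occurrences, and depend only on the model unless indicated. We identify measures with their densities, and the pairing $\ip\cdot\cdot$ is bilinear. The letter $J$ always denotes an interval of length one. The function $\psi$ is smooth and decays exponentially together with its derivatives. For $d=1$ it is a multiple of $\sech^\nu(bx)$ for some $b>0$. In particular, $g$ is a Schwartz function in both models. Note that $\ip g{\psi^2}=1$ and $\ip{\nabla g}{\psi^2}=0$. We set
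\[
\omega=\int\partial_1g\,\partial_1(\psi^2)=4(q-1)\int g\,(\partial_1\psi)^2>0 .
\]

\section{Local estimates for the Feynman--Kac measure}\label{sec:FK}

In this section we use the spectral method of Nagaev and Guivarc'h \cite{HH}, which \cite{Schmidt} applies to confining potentials. For a kernel $K$ let $\|K\|_*=\sup_x\int|K(x,y)|\dd y$. The kernels below are symmetric and continuous, so this is their operator norm on both $L^1$ and $L^\infty$. We extend $\sigma^2$ to complex functions as a quadratic form, without conjugation.

\subsection{Semigroup bounds}

\begin{lemma}\label{lem:semigroup}
\textup{(i)} We have $e^{-sH}=\psi\otimes\psi+G_s$, where $G_s\psi=0$, $G_s$ is positive semidefinite, and
\[
\sup_x\|G_s(x,\cdot)\|_k\le Cw_k(s),\qquad w_k(s):=\big(1+s^{-\frac d2(1-\frac1k)}\big)e^{-cs},\qquad 1\le k\le\infty .
\]
\textup{(ii)} For complex $f$ with $\|f\|_\infty\le c$ there are a rank one projection $P_f$ and a number $\Lambda(f)$ such that
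\begin{gather*}
\|e^{-s(H-f)}-e^{s\Lambda(f)}P_f\|_*\le Ce^{-cs},\qquad \|e^{-s(H-f)}\|_*\le Ce^{s\operatorname{Re}\Lambda(f)},\\
\|P_f-\psi\otimes\psi\|_*\le C\|f\|_\infty,\qquad \Lambda(f)=\ip f{\psi^2}+\tfrac12\sigma^2(f)+O(\|f\|_\infty^3).
\end{gather*}
\textup{(iii)} For each compact $\mathcal K\subset\R\setminus\{0\}$ there are $C',c'>0$ such that $\|e^{-s(H-i\theta(g-1)-f)}\|_*\le C'e^{-c's}$ whenever $\theta\in\mathcal K$ and $\|f\|_\infty\le c'$.
\end{lemma}

\begin{proof}
For real $\theta$ let $H^\theta=H-i\theta(g-1)=H_0+i\theta-(\lambda+i\theta)g$. Since $g$ vanishes at infinity, $ge^{-sH_0}$ is compact on $L^1$ for $s>0$. By Duhamel's formula, so is $e^{-H^\theta}-e^{-i\theta}e^{-H_0}$. Hence the spectrum of $e^{-H^\theta}$ on $L^1$ outside the disc of radius $e^{-E}$ consists of isolated eigenvalues of finite multiplicity. Their generalized eigenspaces are invariant under the semigroup, and they lie in $L^2$ because $e^{-H^\theta}$ maps $L^1$ to $L^2$. So these eigenvalues come from $L^2$ eigenvalues of $H^\theta$.

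As $\psi>0$, it is the ground state of $H$. Thus $\operatorname{Re}\ip{\bar\phi}{H^\theta\phi}=\ip{\bar\phi}{H\phi}\ge0$, with equality only for multiples of $\psi$. For $\theta\ne0$ the function $\psi$ is not an eigenfunction of $H^\theta$, so the spectral radius is less than one. Then $\|e^{-sH^\theta}\|_*<1$ for some $s$. This inequality is stable under small bounded perturbations, and (iii) follows by compactness.

For $\theta=0$, self-adjointness shows that $1$ is an algebraically simple eigenvalue and that the rest of the spectrum lies in a smaller disc. This gives (i) for $k=1$. For $k=\infty$, use $e^{-sH}(x,y)\le Cp_s(x-y)$ when $s\le1$, and $G_s=G_{s-1/2}e^{-H/2}$ when $s>1$. Interpolation gives the other values of $k$.

Finally, $f\mapsto e^{-(H-f)}$ is analytic from $L^\infty$ to the bounded operators on $L^1$. Part (ii) is the perturbation theory of an isolated simple eigenvalue \cite[Chapter~VII]{Kato}, with the second order Rayleigh--Schr\"odinger formula for $\Lambda$.
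\end{proof}

By (i), the total mass of $\M^t_x$ is at most $C(\psi(x)+e^{-ct})$. Also $H^{-1}=\int_0^\infty G_s\dd s$, and $\sigma^2(f)>0$ for every real nonconstant $f$.

\begin{lemma}\label{lem:local}
The following bounds hold uniformly in $x$, $J$ and $t\ge1$.

\textup{(i)} Let $Z\ge0$ depend only on $W^2,\dots,W^n$ and on one half of $W^1$, namely its restriction to $[0,t/2]$ or to $[t/2,t]$. Viewing that half as a path of duration $t/2$, we have
\[
\MM_x[Z;\,S\in J]\le Ct^{-1/2}\sup_z\big(\M^{t/2}_z\otimes(\M^t_x)^{\otimes(n-1)}\big)[Z].
\]

\textup{(ii)} $\MM_x(S\in J)\le Ct^{-1/2}(\psi(x)+e^{-ct})$.

\textup{(iii)} Let $\zeta=\sum_j\ip{f_j}{\xi^j_t}$, where the $f_j$ are real and bounded and $\sum_j\sigma^2(f_j)=1$. There is $C_f$ such that, for $0\le a\le\sqrt t/C_f$,
\[
\MM_x(\zeta\ge a,\,S\in J)\le Ct^{-1/2}\exp\big(-a^2/2+C_fa^3/\sqrt t\big).
\]
\end{lemma}

\begin{proof}
Fix a small $\theta_0>0$. A multiple of a Fej\'er kernel with Fourier transform supported in $[-\theta_0,\theta_0]$ dominates $\mathbf 1_{[0,1]}$. Hence, for $Z\ge0$,
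\begin{equation}\label{eq:fejer}
\MM_x[Z;\,S\in J]\le C\int_{-\theta_0}^{\theta_0}\big|\MM_x[Ze^{i\theta S}]\big|\dd\theta .
\end{equation}
For (i), apply the Markov property to $W^1$ at time $t/2$. The half on which $Z$ does not depend contributes at most $\|e^{-tH^\theta/2}\|_*\le Ce^{-c\theta^2t}$, by Lemma~\ref{lem:semigroup}(ii). Integrating over $\theta$ gives the claim. If $Z$ depends on the first half, then only $z=x$ occurs. Taking $Z=1$ therefore gives (ii).

For (iii) we may assume $\ip{f_j}{\psi^2}=0$. Then
\[
\sum_j\operatorname{Re}\Lambda\Big(\frac{af_j}{\sqrt t}+i\theta(g-1)\Big)\le\frac{a^2}{2t}+C_f\frac{a^3}{t^{3/2}}-c\theta^2 .
\]
Now use \eqref{eq:fejer} with $Z=e^{a\zeta-a^2}$.
\end{proof}

\subsection{The local limit theorem}

Let $\PP^\psi_x$ be the law of $n$ independent diffusions with drift $\nabla\log\psi$ started at $x$. On $\cF_T$,
\begin{equation}\label{eq:doob}
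\mathrm d\PP^\psi_x=\prod_j\frac{\psi(W^j_T)}{\psi(x)}\dd(\M^T_x)^{\otimes n}.
\end{equation}
From now on, $Z_t$ is a vector made of the endpoints $W^j_t$ and finitely many variables $\ip f{\xi^j_t(u)}$ with $f$ bounded. Its counterpart $Z$ is made of the $Y^j$ and the variables $\ip f{\xi^j(u)}$, with the $Y^j$ independent of $\xi(\cdot)$. Further, $F_t$ is any $\cF_T$-measurable variable with values in $[0,1]$, where $T=o(t)$.

\begin{lemma}\label{lem:llt}
Let $\mathfrak m$ be the measure on pairs $(s,z)$ given by $\mathfrak m(\Psi)=\iint\mathfrak p(0,y)\,\mathbf E_y[\Psi(s,Z)]\dd y\dd s$. Suppose that $\Psi$ is bounded, is continuous $\mathfrak m$-almost everywhere, and vanishes for large $|s|$. Then, for each $x$,
\[
\sqrt t\,\MM_x[F_t\Psi(S,Z_t)]=(\psi(x)\|\psi\|_1)^n\,\EE^\psi_x[F_t]\,\mathfrak m(\Psi)+o(1).
\]
\end{lemma}

\begin{proof}
First take $\Psi(s,z)=\varphi(s)e^{i\mathbf v\cdot z}$, where $\varphi$ is integrable and $\hat\varphi$ has compact support. The left side is
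\begin{equation}\label{eq:inversion}
\frac{\sqrt t}{2\pi}\int\hat\varphi(\theta)\,\MM_x\big[F_te^{i\theta S+i\mathbf v\cdot Z_t}\big]\dd\theta .
\end{equation}
Apply the Markov property at time $T$ and at the finitely many times $ut>0$ that occur in $Z_t$. After time $T$, each path contributes a product of operators $e^{-s(H^\theta-if/\sqrt t)}$, with $f$ real and $\ip f{\psi^2}=0$, applied to a function $e^{i\mathbf v_j\cdot y}$. By Lemma~\ref{lem:semigroup}, the expectation in \eqref{eq:inversion} is $O(e^{-c\theta^2t})$ for $|\theta|\le\theta_0$, and is exponentially small on the rest of the support of $\hat\varphi$. We may therefore substitute $\theta=\theta'/\sqrt t$ and use dominated convergence.

Fix $\theta'$. For each path, the part of the phase accumulated before time $T$ has the form $t^{-1/2}\int_0^Tf(W_s)\dd s$ with $\ip f{\psi^2}=0$. By Lemma~\ref{lem:semigroup}(ii), its exponential moment of any fixed real order $a$ is at most $Ce^{C_fa^2T/t}$. So it tends to zero in measure and can be dropped. By the same lemma, the product of operators for the $j$-th path, applied to $e^{i\mathbf v_j\cdot y}$, converges uniformly to $\psi\cdot\int\psi(y)e^{i\mathbf v_j\cdot y}\dd y$ times the corresponding Gaussian characteristic function. With \eqref{eq:doob} we obtain
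\[
\MM_x\big[F_te^{i\theta'S/\sqrt t+i\mathbf v\cdot Z_t}\big]=(\psi(x)\|\psi\|_1)^n\,\EE^\psi_x[F_t]\;\mathbf E\big[e^{i\theta'\Sigma+i\mathbf v\cdot Z}\big]+o(1).
\]
Fourier inversion in $\theta'$ gives the asserted formula for this $\Psi$.

We conclude by the usual smoothing argument \cite[Chapter~10]{Breiman}. Passing to subsequences, assume that $\EE^\psi_x[F_t]$ converges. Fix an integrable $\varphi_0>0$ whose Fourier transform has compact support. The case $\varphi(s)=\varphi_0(s)e^{ias}$, $a\in\R$, and L\'evy's continuity theorem show that the finite measures $\sqrt t\,\varphi_0(s)\,\MM_x[F_t;S\in\mathrm ds,Z_t\in\mathrm dz]$ converge weakly to the appropriate multiple of $\varphi_0\mathfrak m$. It remains to test them against $\Psi/\varphi_0$.
\end{proof}

\section{Quadratic approximation}\label{sec:approx}

We now prove Proposition~\ref{prop:approx}. The starting point is Kac's moment formula, as in the classical theory of intersection local times \cite{Chen}. Here we apply it to the centered measure $\ell_t-t\psi^2$, and we cut it at every occurrence of the ground state projection.

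\subsection{Moments of the centered occupation measure}

Consider a single path, and let $K_m$ be the density of the signed measure $\M^t_z[\xi_t^{\otimes m}]$ on $(\R^d)^m$. For $d=1$ we have $K_m(y_1,\dots,y_m)=\M^t_z[\prod_i\xi_t(y_i)]$ at every point. In that case $H^{-1}$ has a bounded kernel, so $\sigma(f)$ is defined for finite signed measures $f$. For a bounded real operator $B$ on $L^2$, put
\[
\sigma_B^2=\int_0^\infty\|B\psi G_s\psi B^*\|_{\mathrm{HS}}\dd s .
\]
The integrand is at most $C\|B\|^2w_2(s)$, which is integrable since $d\le3$. By dominated convergence, $B\mapsto\sigma_B$ is continuous along strongly convergent sequences.

\begin{lemma}\label{lem:moments}
Let $1\le m\le t$ and $h=m/t$. The following hold uniformly in the starting point $z$.
\begin{enumerate}
\item[(a)] In model \textup{(M)}, $\|K_m\|_k^{1/m}\le C\sqrt m$ for $k=2,\dots,q$.
\item[(b)] $\|B^{\otimes m}K_m\|_2^{1/m}\le C\sqrt m\,(\sigma_B+\|B\|h^{1/6})$.
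\item[(c)] If $d=1$, then $|\ip{K_m}{f^{\otimes m}}|^{1/m}\le C\sqrt m\,(\sigma(f)+\|f\|_\TV h^{1/6})$ for every finite signed measure $f$.
\item[(d)] If $d=1$, then $|K_m(y,\dots,y)|^{1/m}\le C\sqrt m\,(\psi(y)+\sqrt h)$ for every $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let kernels act on measures from the right. For a continuous integrable function $\phi$, let $\phi\cD_y$ be the signed measure $\phi(y)\delta_y-\psi(y)^2\phi$. Ordering the $m$ times and using the Markov property gives
\begin{equation}\label{eq:kac}
t^{m/2}K_m(y_1,\dots,y_m)=\sum_{\pi}\int_{s_0+\dots+s_m=t}\big\langle\delta_ze^{-s_0H}\cD_{y_{\pi(1)}}e^{-s_1H}\cdots\cD_{y_{\pi(m)}}e^{-s_mH},1\big\rangle\dd\mathbf s ,
\end{equation}
where $\pi$ runs over all permutations. Replace each $e^{-sH}$ by $\psi\otimes\psi$ or by $G_s$. This produces $2^{m+1}$ words. A word with $j\ge1$ projections is a tensor product of one initial block, $j-1$ interior blocks and one final block, of the respective forms
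\[
\ip{\delta_zG\cD\cdots G\cD}{\psi},\qquad\ip{\psi\cD G\cD\cdots G\cD}{\psi},\qquad\ip{\psi\cD G\cdots\cD G}{1}.
\]
The \emph{length} of a block is its number of factors $\cD$. The initial and final blocks may have length zero.

Each of (a)--(d) involves a seminorm $\cN$ on functions of any number $r$ of variables, namely $\|F\|_k$, $\|B^{\otimes r}F\|_2$, $|\ip F{f^{\otimes r}}|$ or $|F(y,\dots,y)|$. It is symmetric in the variables and multiplicative under tensor products. It also satisfies $\cN(F)\le\mathsf b^r\|F\|_k$, where $(\mathsf b,k)$ is $(1,k)$, $(\|B\|,2)$, $(\|f\|_\TV,\infty)$ or $(1,\infty)$. In each case $w_k$ is integrable. For (a) this is exactly the condition $d(k-1)<2k$.

Define the \emph{weight} of a block as the integral of its seminorm over all its time variables in $(0,\infty)$. By Lemma~\ref{lem:semigroup}(i), for every finite signed measure $\mu$,
\[
\big\|\,\|\mu G_s\cD_y\|_\TV\big\|_{L^k(\mathrm dy)}\le Cw_k(s)\|\mu\|_\TV,\qquad \|\mu G_s\|_1\le Cw_1(s)\|\mu\|_\TV,\qquad\|\psi\cD_y\|_\TV\le C\psi(y).
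\]
Applying these bounds from the last variable to the first, we see that a block of length $r$ has weight at most $C(C\mathsf b)^r$. The word without projections likewise contributes at most $C(C\mathsf b)^m$: eliminate $s_m$, and use that $w_1$ is bounded.

Suppose that $\mathsf c\ge C\mathsf b$ is such that every interior block of length $r$ has weight at most $h\mathsf c^r$. The time variables of $j$ projections range over a simplex of volume at most $t^{j-1}/(j-1)!$, and $(ht)^{j-1}/(j-1)!\le e^m$. Thus \eqref{eq:kac} gives $t^{m/2}\cN(K_m)\le C\,m!\,(2e\mathsf c)^m$, that is,
\begin{equation}\label{eq:master}
\cN(K_m)^{1/m}\le C\sqrt m\;\mathsf c\sqrt h .
\end{equation}

It remains to choose $\mathsf c$. An interior block of length one vanishes, because $\ip{\psi\cD_y}\psi=0$. Hence $\mathsf c=Ch^{-1/2}$ is admissible in (a).

Since $G_s\psi=0$, an interior block of length two equals $\psi(y_1)G_s(y_1,y_2)\psi(y_2)$. Its weight is $\sigma_B^2$ in (b). In (c) its weight is $\sigma^2(f)/2$, because $G_s$ is positive semidefinite. For longer blocks it suffices that $\mathsf c\ge C\mathsf bh^{-1/3}$. So we take $\mathsf c=\sigma_Bh^{-1/2}+C\mathsf bh^{-1/3}$ in (b), and the same with $\sigma(f)$ in (c).

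In (d), use also that $|\ip{\mu G_s\cD_y}\psi|\le C\psi(y)w_\infty(s)\|\mu\|_\TV$. Both ends of an interior block of length $r\ge2$ then supply a factor $\psi(y)$, so its weight is at most $C^r\psi(y)^2$. We take $\mathsf c=C(1+\psi(y)h^{-1/2})$. In each case \eqref{eq:master} is the stated bound.
\end{proof}

\subsection{Approximating mutual intersections}

\begin{proof}[Proof of Proposition~\ref{prop:approx} in model \textup{(M)}]
Let $\varrho_\varepsilon=\psi^2*p_\varepsilon$ and $\xi^j_\varepsilon=\xi^j_t*p_\varepsilon$. Expand
\[
t^{1-q}\int\prod_j(\ell^j_t*p_\varepsilon)=\sum_{\mathcal J\subset\{1,\dots,q\}}R_{\mathcal J,\varepsilon},\qquad
R_{\mathcal J,\varepsilon}=t^{1-|\mathcal J|/2}\int\varrho_\varepsilon^{\,q-|\mathcal J|}\prod_{j\in\mathcal J}\xi^j_\varepsilon .
\]
As $\varepsilon\to0$, the terms with $|\mathcal J|\le1$ have total limit $t+S$. A term with $\mathcal J=\{i,j\}$ is the inner product of $\varrho_\varepsilon^{(q-2)/2}\xi^i_\varepsilon$ and $\varrho_\varepsilon^{(q-2)/2}\xi^j_\varepsilon$, which we split using $\Pi_N$ and $1-\Pi_N$. Put $B_\varepsilon f=(1-\Pi_N)\big(\varrho_\varepsilon^{(q-2)/2}(f*p_\varepsilon)\big)$. Then, in $\MM_x$-measure,
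\begin{equation}\label{eq:expandM}
R-Q_N(\xi_t)=\lim_{\varepsilon\to0}\Big(\sum_{i<j}\ip{B_\varepsilon\xi^i_t}{B_\varepsilon\xi^j_t}+\sum_{|\mathcal J|\ge3}R_{\mathcal J,\varepsilon}\Big).
\end{equation}

Write $\xi^1_t=(\xi'+\xi'')/\sqrt2$, where $\xi'$ and $\xi''$ are the fluctuation fields of the two halves of $W^1$. By linearity, each term in \eqref{eq:expandM} splits into at most two terms to which Lemma~\ref{lem:local}(i) applies. That lemma supplies the factor $Ct^{-1/2}$. We are left with $m$-th moments under a product of measures $\M^t_z$ and $\M^{t/2}_z$. Let $K^j_m$ be the moment density for the $j$-th factor, and let $h=m/t\le1/2$.

Since $m$ is even, no absolute values are needed. Up to the bounded masses of the paths not involved, the $m$-th moment of a pair term is at most
\[
\big|\ip{B_\varepsilon^{\otimes m}K^i_m}{B_\varepsilon^{\otimes m}K^j_m}\big|\le\big(Cm(\sigma_{B_\varepsilon}+h^{1/6})^2\big)^m ,
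\]
by Lemma~\ref{lem:moments}(b) and $\|B_\varepsilon\|\le C$. If $|\mathcal J|=k\ge3$, then H\"older's inequality and Lemma~\ref{lem:moments}(a) bound the moment by
\[
(Ct^{1-k/2})^m\prod_{j\in\mathcal J}\|K^j_m*p_\varepsilon^{\otimes m}\|_k\le(Cmh^{k/2-1})^m .
\]
As $\varepsilon\to0$, $B_\varepsilon$ converges strongly to $B^N=(1-\Pi_N)\psi^{q-2}$. Minkowski's inequality and Fatou's lemma now give
\[
\MM_x\big[|R-Q_N(\xi_t)|^m;\,S\in J\big]\le t^{-1/2}\big(Cm(\sigma_{B^N}^2+h^{1/3})\big)^m .
\]
Finally, $B^N\to0$ strongly as $N\to\infty$, so $\sigma_{B^N}\to0$.
\end{proof}

\subsection{Approximating self-intersections}

In model (S) we use a Taylor expansion, which is useful only where $\psi^2$ is not too small. The right cutoff depends on the order of the moment. With $h=m/t$, let $\Omega=\{\psi^2\ge h\}$ and $O=\R\setminus\Omega$. The explicit form of $\psi$ gives
\begin{equation}\label{eq:psi-tail}
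\|\psi\mathbf 1_O\|_1+\|\psi\mathbf 1_O\|_\infty\le C\sqrt h .
\end{equation}
We write $\|Z\|_{(m)}=\sup_z\M^{t/2}_z[|Z|^m]^{1/m}$. Since total masses are bounded, $\|Z\|_{(m)}\le C\|Z\|_{(m')}$ for $m\le m'$.

\begin{lemma}\label{lem:far}
For all integers $k\ge1$ and $1\le m\le t$, we have $\big\|\int_OL_{t/2}^k\big\|_{(m)}\le C_kh^k$.
\end{lemma}

\begin{proof}
By Kac's formula, the $m$-th moment of $\int_O\ell_{t/2}^k$ is a sum of $(km)!$ time-ordered integrals. Each is a chain of $km+1$ kernels $e^{-sH}$ that starts at $z$, visits each of $y_1,\dots,y_m\in O$ exactly $k$ times, and ends at a free point. Bound each kernel by $\psi\otimes\psi+|G_s|$ and expand into words.

Remove the kernels from last to first. If the right endpoint of the current kernel occurs earlier in the chain, bound the kernel by its supremum. Otherwise integrate out that endpoint. Both bounds are uniform in the left endpoint. A factor $|G_s|$ costs $Cw_\infty(s)$, or $Cw_1(s)$ in the last position. By \eqref{eq:psi-tail}, a projection costs $C\sqrt h$ in the first or last position, and $Ch$ elsewhere.

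After integrating over time, a word with $j\ge1$ projections contributes at most $C^{km}(ht)^{j-1}/(j-1)!\le C^{km}e^m$. The word without projections contributes at most $C^{km}$. Hence the moment is at most $(C_km)^{km}$, and it remains to divide by $(t/2)^{km}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx} in model \textup{(S)}]
Let $\Omega_N\supset[-N,N]$ be a compact interval containing the supports of $v_1,\dots,v_N$. Take $\delta$ so small that $\Omega\supset\Omega_N$. For a density $L$, put $\mathsf r=L/\psi^2-1$ and $\eta=\sqrt t\,\psi^q\mathsf r$. When $L=L_t$,
\[
R=\frac tq\int\psi^{2q}\big((1+\mathsf r)^q-1-q\mathsf r\big),\qquad
\frac{q-1}2\int_\Omega\eta^2=Q_N(\xi_t)+\frac{q-1}2\int_\Omega(\eta-\Pi_N\eta)^2 .
\]
Let $a=\min(3,q+1)>2$. For $\mathsf r\ge-1$ we have $|(1+\mathsf r)^q-1-q\mathsf r-\binom q2\mathsf r^2|\le C(|\mathsf r|^a+|\mathsf r|^{q+2})$. Therefore $|R-Q_N(\xi_t)|\le C\sum_{i=1}^3\cE_i(L_t)$, where
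\[
\cE_1(L)=\int_\Omega(\eta-\Pi_N\eta)^2,\qquad
\cE_2(L)=t\int_\Omega\psi^{2q}\big(|\mathsf r|^a+|\mathsf r|^{q+2}\big),\qquad
\cE_3(L)=t\int_O(L^q+\psi^{2q}).
\]
Each $\cE_i$ is convex in $L$, and $L_t$ is the average of the occupation densities of the two halves of the path. By Lemma~\ref{lem:local}(i), it is enough to show that each $\|\cE_i(L)\|_{(m)}/m$ is small for $L=L_{t/2}$.

\emph{The term $\cE_3$.} With $k=\lceil q\rceil$ we have $L^q\le h^{q-1}L+h^{q-k}L^k$. Lemma~\ref{lem:far} and \eqref{eq:psi-tail} give $\|\cE_3\|_{(m)}\le Cth^q=Cmh^{q-1}$.

\emph{The term $\cE_2$.} Let $m'=m\lceil q+2\rceil$, which is even, and is at most $t/2$ if $\delta$ is small. By Lemma~\ref{lem:moments}(d),
\begin{equation}\label{eq:relative}
\|\mathsf r(y)\|_{(m')}\le C\sqrt h/\psi(y)\le C,\qquad y\in\Omega .
\end{equation}
Since $2q-a>0$, Minkowski's inequality gives $\|\cE_2\|_{(m)}\le Cth^{a/2}\int\psi^{2q-a}\le Cmh^{a/2-1}$.

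\emph{The term $\cE_1$.} On $\Omega\setminus\Omega_N$ we have $\Pi_N\eta=0$, and \eqref{eq:relative} gives $\|\eta(y)^2\|_{(m)}\le Cm\,g(y)$. For $y\in\Omega_N$, write
\[
(\eta-\Pi_N\eta)(y)=\sqrt2\,\ip{f_y}{\xi_{t/2}},\qquad f_y=\psi^{q-2}\Big(\delta_y-\sum_{k\le N}v_k(y)v_k\Big),\qquad\|f_y\|_\TV\le C_N .
\]
Lemma~\ref{lem:moments}(c) and Minkowski's inequality yield
\[
\|\cE_1\|_{(m)}\le Cm\Big(\int_{\Omega_N}\sigma^2(f_y)\dd y+C_Nh^{1/3}+\int_{|y|>N}g\Big).
\]
The Gaussian field satisfies $\mathbf E\,\xi(y)^2=\sigma^2(\delta_y)\le C\psi(y)^2$, so $\mathbf E\|\psi^{q-2}\xi\|_2^2<\infty$. The first integral is at most $\mathbf E\|(1-\Pi_N)\psi^{q-2}\xi\|_2^2$, and hence tends to zero as $N\to\infty$. We finish by choosing $N$ large and then $\delta$ small.
\end{proof}

\section{Exact asymptotics: Proof of Theorems~\ref{thm:tail}, \ref{thm:paths}, \ref{thm:fluct} and Corollary~\ref{cor:gibbs}}\label{sec:main}

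\subsection{The contribution of one center}

Under $\MM_x$ we abbreviate $\Gamma=\Gamma(\xi_t)$ and $Q_N=Q_N(\xi_t)$. We first show that large negative values of $S$ do not contribute to \eqref{eq:tilt}, provided that $\Gamma$ is bounded.

\begin{lemma}\label{lem:UI}
There is $\delta_1>0$ such that, for all $x$ and $1\le r\le\delta_1t$,
\[
\MM_x\big(S\in[-r-1,-r],\ U_t\ge0,\ |\Gamma|\le1\big)\le Ct^{-1/2}e^{-(1+\kappa/8)\lambda r}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local}(ii) we may assume that $r$ is large. Let $J=[-r-1,-r]$. On the event in question, $R\ge r$. Let $m$ be the even integer in $[2\lambda r,2\lambda r+2)$. Apply Proposition~\ref{prop:approx} with $\epsilon=\kappa/(8e(\lambda+1))$ and a fixed large $N\ge N_0$. For small $\delta_1$, Markov's inequality gives
\[
\MM_x\big(|R-Q_N|\ge\kappa r/4,\ S\in J\big)\le t^{-1/2}e^{-m}\le t^{-1/2}e^{-2\lambda r}.
\]
So we may assume that $Q_N\ge(1-\kappa/4)r$.

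Consider the span of the finitely many linear functionals that occur in $Q_N$, $\Sigma$ and $\Gamma$. A functional of variance zero under $\mathbf P$ has constant test functions, so it vanishes both on $\cH$ and on $\xi_t$. Choose a basis of the span modulo such functionals that is orthonormal for the covariance. Let $\zeta$ be the vector of its values at $\xi_t$. Some element of $\cH$ with norm $|\zeta|$ gives the same values. Since $\Sigma(\xi_t)^2=S^2/t\le4\delta_1r$, Lemma~\ref{lem:gauss}(i) shows that
\[
\tfrac{1-\kappa}2|\zeta|^2\ge(1-\kappa/4)\lambda r-C(4\delta_1r+1)\ge(1-\kappa/2)\lambda r
\]
for small $\delta_1$ and large $r$. Hence $|\zeta|^2/2\ge(1+\kappa/2)\lambda r$.

It follows that $\mathbf e\cdot\zeta\ge a:=\sqrt{2(1+\kappa/4)\lambda r}$ for some $\mathbf e$ in a fixed finite net of the unit sphere. Apply Lemma~\ref{lem:local}(iii) to each $\mathbf e\cdot\zeta$. The error term $C_fa^3/\sqrt t$ is at most $\kappa\lambda r/8$ when $\delta_1$ is small.
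\end{proof}

Let $\chi$ be a Lipschitz probability density on $\R^d$, supported in the ball $B(0,\rho)$ with $\rho\le1$. For a bounded Lipschitz function $\varphi$, put
\[
c_\chi(\varphi)=\int\chi(y)\,\mathfrak p(0,y)\int_0^\infty e^{-\lambda a}\,\mathbf E_y\big[e^{\lambda Q}\varphi(a,Z)\big]\dd a\dd y .
\]

\begin{proposition}\label{prop:laplace}
For all small $\delta>0$ and each $x$,
\[
\sqrt t\,\MM_x\big[F_t\,\varphi(U_t,Z_t)\,\chi(\Gamma)\,e^{-\lambda S};\ U_t\ge0,\ \cG_\delta(0)\big]=(\psi(x)\|\psi\|_1)^n\,\EE^\psi_x[F_t]\,c_\chi(\varphi)+o(1).
\]
The left side is bounded in absolute value by $C_{\chi,\varphi}(\psi(x)+e^{-ct})^c$, uniformly in $x$ and $t\ge1$.
\end{proposition}

\begin{proof}
On $\cG_\delta(0)$ we have $|S|\le C\delta t\le\delta_1t$. Split the range of $S$ into unit intervals. For the intervals in $[-1,\infty)$, use Lemma~\ref{lem:local}(ii) and the decay of $e^{-\lambda S}$. For $[-r-1,-r]$ with $r\ge1$, take a weighted geometric mean of Lemmas~\ref{lem:local}(ii) and~\ref{lem:UI}. It bounds the relevant mass by
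\[
Ct^{-1/2}(\psi(x)+e^{-ct})^ce^{-(1+\kappa/16)\lambda r}.
\]
Summing over the intervals proves the uniform bound. It also shows that $\{|S|>K\}$ contributes $O(e^{-cK})$, uniformly in $t$.

Now restrict to $\{|S|\le K\}$, where the integrand is bounded. The condition $\cG_\delta(0)$ can be dropped. Indeed, if it fails, then one of finitely many bounded linear statistics of the $L^j_t$ deviates by a fixed amount. By Lemma~\ref{lem:semigroup}(ii) and Chernoff's bound, this has exponentially small mass.

Next we replace $U_t=S+R$ by $S+Q_N$. Let $\epsilon>0$. For large $N$ and then large $t$, Proposition~\ref{prop:approx} with $m=2$ gives $\sqrt t\,\MM_x(|R-Q_N|>\epsilon,|S|\le K)\le\epsilon$. Outside this event, the replacement changes $\varphi$ by $O(\epsilon)$, and it changes the indicator only if $|S+Q_N|\le\epsilon$. Enlarge $Z_t$ so that it includes $\Gamma$ and the arguments of $Q_N$. Lemma~\ref{lem:llt} gives
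\[
\limsup_{t\to\infty}\sqrt t\,\MM_x\big(|S+Q_N|\le\epsilon,\ |S|\le K\big)\le C\epsilon ,
\]
with $C$ independent of $N$. So the replacement costs $O_K(\epsilon)$.

After the replacement, Lemma~\ref{lem:llt} applies, because for each $z$ the integrand is discontinuous at no more than three values of $s$. It gives the asserted formula with $c_\chi(\varphi)$ replaced by
\[
\int\chi(y)\,\mathfrak p(0,y)\,\mathbf E_y\Big[\int_{-K}^Ke^{-\lambda s}\mathbf 1_{\{s+Q_N\ge0\}}\,\varphi(s+Q_N,Z)\dd s\Big]\dd y .
\]
Let $N\to\infty$, $\epsilon\to0$ and $K\to\infty$, in this order, using Lemma~\ref{lem:gauss}(ii). The substitution $a=s+Q$ gives $c_\chi(\varphi)$.
\end{proof}

\subsection{Integrating over the center}

We break the shift invariance by inserting an integral that is almost equal to one. This is a version of the collective coordinate method from physics; see for example \cite{ZL}. Put
\[
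\Gamma_t(x)=-\sqrt t\,\nabla\Phi_t(x),\qquad \Xi=(n\omega\sqrt t)^d\int_{|x|\le t^2}\mathbf 1_{\cG_\delta(x)}\,\chi(\Gamma_t(x))\dd x .
\]
Note that $\Gamma_t(x)$ is the value of $\Gamma(\xi_t)$ for the shifted paths $W^j-x$.

\begin{lemma}\label{lem:center}
Let $\delta$ be small. On $\cG_\delta(x)$ the maximizer $X_t$ is unique, and
\begin{equation}\label{eq:center}
|X_t-x|\le C|\nabla\Phi_t(x)|\le C\delta,\qquad\Phi_t(X_t)-\Phi_t(x)\le C|\nabla\Phi_t(x)|^2 .
\end{equation}
We always have $\Xi\le1+C\delta$. Given $A_t$, the events $\cG_\delta(X_t)$ and $\{\Xi\ge1-C\delta\}$ have probability tending to one.
\end{lemma}

\begin{proof}
The function $\Phi(y)=n\int g(z-y)\psi(z)^2\dd z$ vanishes at infinity. By H\"older's inequality its only maximizer is $0$, and its Hessian there is $-n\omega\,\mathrm{Id}$. On $\cG_\delta(x)$, the function $\Phi_t(x+\cdot)-\Phi$ and its derivatives up to order two are bounded by $C\delta$. So there is a fixed $r_0$ such that, for small $\delta$, the function $\Phi_t$ is uniformly concave on $B(x,2r_0)$ and all its maximizers lie in $B(x,r_0)$. This gives uniqueness and \eqref{eq:center}.

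Let $\mathcal X$ be the set of $x$ with $|x|\le t^2$ for which $\cG_\delta(x)$ holds. If it is nonempty, it lies in $B(X_t,C\delta)$, where $\Gamma_t$ is injective by concavity. At points of $\mathcal X$ the Jacobian of $\Gamma_t$ is $(n\omega\sqrt t)^d(1+O(\delta))$. Therefore
\begin{equation}\label{eq:Xi}
\Xi=(1+O(\delta))\int_{\Gamma_t(\mathcal X)}\chi\le1+C\delta .
\end{equation}

A shift by $y$ moves a probability measure by at most $|y|$ in $\|\cdot\|_{\mathrm{BL}}$. So \eqref{eq:park} and \eqref{eq:center} imply that $\PP(\cG_{\delta'}(X_t)\mid A_t)\to1$ for every $\delta'>0$. On $\cG_{\delta/2}(X_t)$, the paths come within a bounded distance of $X_t$. The part of this event where $|X_t|>t^2-1$ thus has probability at most $Ce^{-ct^3}$, which is $o(\PP(A_t))$ by \eqref{eq:chen}. On the remaining part, $\mathcal X\supset B(X_t,\delta/2)$. Uniform concavity then gives $\Gamma_t(\mathcal X)\supset B(0,c\delta\sqrt t)$, so the integral in \eqref{eq:Xi} equals one for large $t$.
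\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:tail} and~\ref{thm:fluct}]
Assume that the test functions in $Z_t$ are Lipschitz, and let $Z_t^x$ be this vector computed for the paths $W^j-x$. Let $\varphi$ be bounded and Lipschitz, and put $\Upsilon=F_t\,\varphi(X_t,U_t,Z_t^{X_t})$. By Lemma~\ref{lem:center},
\[
\EE[\Upsilon\,\Xi;A_t]=\PP(A_t)\big(\EE[\Upsilon\mid A_t]+O(\delta)+o(1)\big).
\]
Where the integrand of $\Xi$ is nonzero, \eqref{eq:center} gives $|X_t-x|\le C\rho/\sqrt t$, and hence $|Z_t^{X_t}-Z_t^x|=O(\rho)$. We may therefore replace $X_t$ by $x$ under the integral, at a cost of $O(\rho)\PP(A_t)$.

For each $x$, shift the paths by $-x$, which does not change $U_t$, and apply \eqref{eq:tilt} and Proposition~\ref{prop:laplace}. The uniform bound there lets us integrate the result over $|x|\le t^2$, since $\psi^c$ is integrable and $t^{2d}e^{-ct}\to0$. We obtain
\begin{multline}\label{eq:final}
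\frac{\PP(A_t)}{t^{(d-1)/2}e^{-n\Theta t}}\Big(\EE[\Upsilon\mid A_t]+O(\delta+\rho)+o(1)\Big)\\
=(n\omega)^d\|\psi\|_1^n\int\psi(x)^n\,\EE^\psi_{-x}[F_t(W+x)]\;c_\chi\big(\varphi(x,\cdot,\cdot)\big)\dd x+o(1).
\end{multline}
The constant in $O(\delta+\rho)$ does not depend on $\chi$. By Lemma~\ref{lem:gauss}(ii), as $\rho\to0$ the factor $c_\chi(\varphi(x,\cdot,\cdot))$ converges boundedly to
\[
\mathfrak p(0,0)\int_0^\infty e^{-\lambda a}\,\mathbf E_0\big[e^{\lambda Q}\varphi(x,a,Z)\big]\dd a .
\]
Take $F_t=\varphi=1$, let $t\to\infty$, and then let $\delta,\rho\to0$. This proves Theorem~\ref{thm:tail} with
\begin{equation}\label{eq:constant-gauss}
\mathsf C=\lambda^{-1}(n\omega)^d\,\|\psi\|_1^n\,\|\psi\|_n^n\;\mathfrak p(0,0)\,\mathbf E_0e^{\lambda Q},
\end{equation}
which we evaluate in the appendix. Taking $F_t=1$ and general $\varphi$ in \eqref{eq:final} then proves Theorem~\ref{thm:fluct}.
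\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
The occupation measures converge because $X_t\to X$ in law and $\PP(\cG_\delta(X_t)\mid A_t)\to1$ for every $\delta$. If $T=o(t)$, then \eqref{eq:final} with $\varphi=1$ gives $\EE[F_t\mid A_t]-\EE^*[F_t]\to0$. Since the family $F_t$ is arbitrary, this is convergence in total variation.

Conversely, suppose that $T\ge ut$ along a sequence, for some $u\in(0,1)$. Put $s^2=n\sigma^2(g)>0$, and consider the $\cF_T$-measurable variable $D_t=u\sqrt t\,(\max\Phi_{ut}-n)$.

Under $\PP^*$, given $X=x$, bounded additive functionals satisfy the central limit theorem with variance $\sigma^2$. This follows from \eqref{eq:doob} and Lemma~\ref{lem:semigroup}(ii). In particular, the event $\cG_\delta(x)$ for time $ut$ has probability tending to one, and $\sqrt t\,\nabla\Phi_{ut}(x)$ is tight. By \eqref{eq:center}, $D_t-u\sqrt t\,(\Phi_{ut}(x)-n)\to0$ in probability. So $D_t$ converges in law to $N(0,us^2)$ under $\PP^*$.

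Given $A_t$, we use the bound $D_t\ge u\sqrt t\,(\Phi_{ut}(X_t)-n)$. By Theorem~\ref{thm:fluct}, the right side converges in law to $\Sigma(\hat\xi(u))$. The bridge $\xi(u)-u\xi(1)$ is independent of $\xi(1)$, so neither the conditioning nor the tilt affects it. As $\Sigma(\hat\xi(1))=0$, the limit is $N(0,u(1-u)s^2)$. This variance is smaller than $us^2$, and hence
\[
\limsup_{t\to\infty}\PP(D_t\le-1\mid A_t)<\lim_{t\to\infty}\PP^*(D_t\le-1).\qedhere
\]
\end{proof}

\subsection{Gibbs measures}

\begin{proof}[Proof of Corollary~\ref{cor:gibbs}]
Let $A_t^u=\{(I_t/t^q)^\tau\ge u\}$. This is the event $A_{ut}$ for the Brownian motions $s\mapsto\sqrt u\,W^j_{s/u}$. We have
\[
\exp\{nt^{1-\gamma}I_t^{\gamma/q}\}=1+\int_0^\infty nt\vartheta u^{\vartheta-1}e^{ntu^\vartheta}\,\mathbf 1_{A_t^u}\dd u .
\]
The function $u^\vartheta-\Theta u$ has its unique maximum at $u_*$. There $\vartheta u_*^{\vartheta-1}=\Theta$, and the second derivative is $-(1-\vartheta)\Theta/u_*$. By Theorem~\ref{thm:tail}, $\PP(A_s)\le C(1+s)^{(d-1)/2}e^{-n\Theta s}$ for all $s>0$. Laplace's method and Theorem~\ref{thm:tail} now give the asymptotics of $\mathcal Z_t$.

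They also show that $\widehat\PP_t$ is, up to $o(1)$ in total variation, a mixture of the laws $\PP(\cdot\mid A^u_t)$ with $u=u_*+o(1)$. We apply Theorem~\ref{thm:paths} to the rescaled motions. Undoing the scaling replaces $\psi$ by $u^{d/4}\psi(\sqrt u\,\cdot)$. The limit law of the occupation measures is weakly continuous in $u$. For fixed $T$, the limit law on $\cF_T$ is continuous in total variation, by \eqref{eq:doob} and Scheff\'e's lemma.
\end{proof}

\appendix

\section{The Gaussian limit: Proof of Lemma~\ref{lem:gauss} and the value of $\mathsf C$}

Let $H_+=H_0-(2q-1)V$ and $H_-=H_0+V$. We use the following nondegeneracy theorem, which goes back to Weinstein \cite{Weinstein} and Kwong \cite{Kwong}.

\begin{lemma}[{\cite[Lemmas~2.1 and~2.2]{CGNT}}]\label{lem:nondeg}
If $q>1$ and $d(q-1)<2q$, then $\ker H_+=\operatorname{span}\{\partial_1\psi,\dots,\partial_d\psi\}$, and $\ip\phi{H_+\phi}\ge0$ for all real $\phi\in H^1$ orthogonal to $V\psi$.
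\end{lemma}

The map $\phi\mapsto V^{1/2}\phi$ from $H^1$ to $L^2$ is compact and injective, and has dense range. So there are eigenpairs
\[
H_0e_k=\mu_kVe_k,\qquad\mu_0\le\mu_1\le\cdots,
\]
such that $(V^{1/2}e_k)$ is an orthonormal basis of $L^2$ and $(e_k)$ is complete in $H^1$. The numbers $1/\mu_k$ are the eigenvalues of $V^{1/2}H_0^{-1}V^{1/2}$. They are square summable because $d\le3$, and summable if $d=1$. By Lemma~\ref{lem:nondeg},
\[
\mu_0=1,\qquad\mu_1=\dots=\mu_d=2q-1<\mu_{d+1}.
\]
We take $e_0=\psi/\sqrt\lambda$, and $e_k$ a positive multiple of $\partial_k\psi$ for $1\le k\le d$. Put $c_k=\ip{e_k}\psi$. Then $c_0=\lambda^{-1/2}$, $c_1=\dots=c_d=0$, and $\sum_kc_k^2/\mu_k=\ip\psi{H_0^{-1}\psi}<\infty$.

Differentiating the equation for $s^{1/(q-1)}\psi(s\,\cdot)$ at $s=1$ shows that $\tilde\psi=\frac1{q-1}\psi+x\cdot\nabla\psi$ satisfies $H_+\tilde\psi=-2E\psi$. Also $\ip\psi{\tilde\psi}=\frac1{q-1}-\frac d2$. Expanding $\tilde\psi$ in the $e_k$ gives
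\begin{equation}\label{eq:sumrule}
\sum_{k>d}\frac{c_k^2}{\mu_k-2q+1}=\frac1{2\lambda(q-1)}-\frac1{2E}\Big(\frac1{q-1}-\frac d2\Big)=\frac{\Theta}{2\lambda E}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
The space $\cH$ consists of the tuples $\zeta=(2\psi\phi^j)_j$ with $\phi^j\in H^1$ and $\phi^j\perp\psi$. Its norm is given by $\frac12\|\zeta\|_\cH^2=\sum_j\ip{\phi^j}{H\phi^j}$. Apply an orthogonal matrix to $(\phi^1,\dots,\phi^n)$ to get $(\phi_1,\dots,\phi_n)$ with $\phi_1=n^{-1/2}\sum_j\phi^j$, and write $\phi_i=\sum_ka_{i,k}e_k$. Then
\begin{equation}\label{eq:coords}
\begin{gathered}
\tfrac12\|\zeta\|_\cH^2=\sum_i\sum_{k\ge1}(\mu_k-1)a_{i,k}^2,\qquad a_{i,0}=-\sqrt\lambda\sum_{k>d}c_ka_{i,k},\\
\Sigma=2\sqrt{n/\lambda}\;a_{1,0},\qquad\Gamma=2\sqrt{(q-1)n\omega/\lambda}\;(a_{1,1},\dots,a_{1,d}).
\end{gathered}
\end{equation}
Let $Q$ be the quadratic form on $\cH$ obtained by omitting $\Pi_N$ from $Q_N$. In both models,
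\begin{equation}\label{eq:Qcoords}
\lambda Q=2(q-1)\sum_{k\ge0}a_{1,k}^2-2\sum_{i\ge2}\sum_{k\ge0}a_{i,k}^2 .
\end{equation}
On $\cH_0=\{\Sigma=0,\Gamma=0\}$ we have $a_{1,0}=\dots=a_{1,d}=0$. Hence on $\cH_0$
\[
\lambda Q(\zeta)\le\frac{2q-2}{\mu_{d+1}-1}\cdot\frac12\|\zeta\|^2_\cH,\qquad\text{and}\qquad\frac{2q-2}{\mu_{d+1}-1}<1 .
\]

Up to finite rank, the map $\zeta\mapsto(\psi^{q-2}\zeta^j)_j$ from $\cH$ to $(L^2)^n$ is diagonal with entries of order $\mu_k^{-1/2}$. It therefore lies in the Schatten class $\mathcal S_4$, and in $\mathcal S_2$ if $d=1$. Consequently, the self-adjoint operators on $\cH$ representing $Q_N$ converge in Hilbert--Schmidt norm to the one representing $Q$. Their traces also converge: they vanish in (M), and in (S) the convergence holds in trace norm.

In particular, the strict bound on $\cH_0$ holds for $Q_N$, uniformly in large $N$. To get (i), decompose $\zeta$ along $\cH_0$ and $\cH_0^\perp$. The second component has norm at most $C(|\Sigma|+|\Gamma|)$, and Young's inequality absorbs the cross term.

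Under $\mathbf P$, the $a_{i,k}$ with $k\ge1$ are independent centered Gaussians with variances $1/(2(\mu_k-1))$. So $\Sigma$ and $\Gamma$ are independent and nondegenerate. Under $\mathbf P_0$, the field $\xi$ is the standard Gaussian on $\cH_0$. Let $\mathsf Q_N$ be the operator representing $Q_N$ on $\cH_0$. Since $\cH_0$ has finite codimension, $\mathsf Q_N$ converges in Hilbert--Schmidt norm and $\tr\mathsf Q_N$ converges. Hence $Q_N(\xi)$ converges in $L^2$. By (i), for $s$ slightly larger than $\lambda$,
\[
\mathbf E_0e^{sQ_N}=e^{s\tr\mathsf Q_N}\,{\det}_2(1-2s\mathsf Q_N)^{-1/2}
\]
stays bounded as $N\to\infty$, where $\det_2$ is the Carleman--Fredholm determinant. Thus $e^{\lambda Q_N}\to e^{\lambda Q}$ in $L^1(\mathbf P_0)$.

Finally, $\mathbf P_y$ is obtained from $\mathbf P_0$ by shifting $(a_{1,1},\dots,a_{1,d})$ by a multiple of $y$. By \eqref{eq:Qcoords} the shift is along an eigenvector of $Q$ orthogonal to $\cH_0$. So the cross term in $Q_N$ tends to zero in $L^2$, and the shift adds a multiple of $|y|^2$ to the limit. This proves (ii).
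\end{proof}

\begin{lemma}
The constant in \eqref{eq:constant-gauss} equals
\begin{multline}\label{eq:constant}
\mathsf C=\frac{\|\psi\|_1^n\|\psi\|_n^n}{\lambda}\Big(\frac{n\lambda\omega}{2\pi}\Big)^{d/2}\Big(\frac{\lambda E}{2\pi n\Theta}\Big)^{1/2}\Big(\frac{(1-1/q)^d}{2\lambda\ip\psi{H_-^{-1}\psi}}\Big)^{(n-1)/2}\\
\times\prod_{k>d}\Big(\frac{(\mu_k-1)^n}{(\mu_k-2q+1)(\mu_k+1)^{n-1}}\Big)^{1/2}.
\end{multline}
In model \textup{(S)} this reduces to \eqref{eq:constant-S}.
\end{lemma}

\begin{proof}
The preceding proof applies, with the same limit $Q$, to any finite rank orthogonal projections that converge strongly to the identity. We use those associated with the basis $(V^{1/2}e_k)$. This amounts to truncating \eqref{eq:Qcoords} at $k\le N$. The quantity $\mathfrak p(0,0)\mathbf E_0e^{\lambda Q_N}$ then factorizes over $i$.

Take $i=1$. By \eqref{eq:coords}, the density of $\Gamma$ at zero is $(\lambda/(2\pi n\omega))^{d/2}$. For $d<k\le N$, the weight $e^{2(q-1)a_{1,k}^2}$ produces the factor $((\mu_k-1)/(\mu_k-2q+1))^{1/2}$, and changes the variance of $a_{1,k}$ to $1/(2(\mu_k-2q+1))$. By \eqref{eq:sumrule}, the new variance of $\Sigma$ tends to $n\Theta/(\lambda E)$. Its density at zero thus tends to $(\lambda E/(2\pi n\Theta))^{1/2}$.

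Take $i\ge2$. For $1\le k\le N$, the weight $e^{-2a_{i,k}^2}$ produces the factor $((\mu_k-1)/(\mu_k+1))^{1/2}$, which equals $(1-1/q)^{1/2}$ when $k\le d$. It changes the variance to $1/(2(\mu_k+1))$. In the limit, the remaining weight $e^{-2a_{i,0}^2}$ then has expectation
\[
\Big(1+2\lambda\sum_{k\ge1}\frac{c_k^2}{\mu_k+1}\Big)^{-1/2}=\big(2\lambda\ip\psi{H_-^{-1}\psi}\big)^{-1/2}.
\]
Multiplying these factors gives \eqref{eq:constant}. The product converges, since its terms are $1+O(\mu_k^{-1})$ in (S) and $1+O(\mu_k^{-2})$ in (M).

In model (S), $\psi$ is a multiple of $\sech^\nu(bx)$. Hence $E=b^2\nu^2/2$ and $V=\frac12b^2\nu(\nu+1)\sech^2(bx)$. The function $e_k/\psi$ is a multiple of the Gegenbauer polynomial $C_k^{(\nu+1/2)}(\tanh bx)$, and $\mu_k=\frac{(\nu+k)(\nu+k+1)}{\nu(\nu+1)}$. The product telescopes:
\[
\prod_{k\ge2}\frac{\mu_k-1}{\mu_k-\mu_1}=\prod_{k\ge2}\frac{k(k+2\nu+1)}{(k-1)(k+2\nu+2)}=2\nu+3 .
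\]
Moreover, $E/\Theta=2\nu+1$ and $\omega=4\nu b^2\int\psi^{2q}\tanh^2(bx)\dd x=4\nu b^2/(2\nu+3)$. Therefore $\mathsf C=\pi^{-1}\sqrt{\nu(2\nu+1)}\;b\|\psi\|_1^2$. Since $\int_\R\sech^a=\mathrm B(a/2,1/2)$ and $\|\psi\|_2=1$, we have $b\|\psi\|_1^2=\mathrm B(\nu/2,1/2)^2/\mathrm B(\nu,1/2)$.
\end{proof}

\end{document}
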